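\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Conjugation-invariant norms on diffeomorphism groups:\\ a short proof of boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Burago, Ivanov and Polterovich showed that if $M$ is a sphere
or a closed three-manifold, then all conjugation-invariant norms on
$\Diff_0(M)$ are equivalent to the trivial norm. We prove their theorem
using a partition of unity in place of surgery on isotopies. The same
proof applies to every closed manifold of dimension at least three,
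including dimension four.
\end{abstract}

\section{Introduction and main results}

\subsection{The boundedness phenomenon}

By a {\it norm} on a group $G$ we always mean a conjugation-invariant
one: a function $\nu:G\to[0,\infty)$ that vanishes exactly at the
identity and satisfies
$$\nu(f^{-1})=\nu(f),\qquad \nu(fg)\le\nu(f)+\nu(g),\qquad
\nu(gfg^{-1})=\nu(f).$$
A norm is {\it fine} if it takes arbitrarily small positive values.
Following \cite{BIP}, we call $G$ {\it meager} if all its norms are
bounded and none is fine. Equivalently, every norm lies between two
positive multiples of the trivial norm, which is equal to $1$ on
$G\setminus\{1\}$.

For a manifold $M$, let $\Diff_0(M)$ be the group of time-one maps of
compactly supported smooth isotopies that start at the identity. Our
aim is a short proof of the main theorem of \cite{BIP}.

\begin{thm}[Burago--Ivanov--Polterovich]\label{thm-main} $\;$
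\begin{itemize}
\item[(i)] If $M$ is a connected manifold, no norm on $\Diff_0(M)$ is fine.
\item[(ii)] If $M$ is a sphere, $\Diff_0(M)$ is meager.
\item[(iii)] If $M$ is a closed connected three-manifold, $\Diff_0(M)$ is meager.
\end{itemize}
\end{thm}

The proof gives the following extension with no additional work.

\begin{thm}\label{thm-all}
Let $M$ be a closed connected manifold of dimension $n\ge3$. Then
$\Diff_0(M)$ is meager. Each of its elements is a product of six
commutators if $n\ne4$, and of eight commutators if $n=4$.
\end{thm}

\subsection{Setting and background}

{\bf Convention:} Manifolds are $C^\infty$, second countable and without
boundary. Throughout, $M$ is connected of dimension $n\ge1$, and
$G=\Diff_0(M)$.

\medskip
For an open set $W\subset M$, extension by the identity makes
$\Diff_0(W)$ a subgroup of $G$. Its conjugate by $\psi\in G$ is
$\Diff_0(\psi(W))$.

For a subset $A$ of a manifold we write $\dim A\le k$ if $A$ is covered
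by the images of countably many smooth maps from manifolds of dimension
at most $k$. Such bounds are preserved by smooth maps and add under
products. If $A\subset\R^N$ and $\dim A<N$, then $A$ has measure zero.

We use two classical theorems, neither of which restricts the dimension.
\begin{itemize}
\item[(A)] The group $\Diff_0(M)$ is simple and perfect (Thurston
\cite{Th}; see \cite[Chapter 2]{Ban}). Arguing in each component, one
sees that $\Diff_0(W)$ is perfect for every open $W\subset M$.
\item[(B)] Every closed manifold carries a Morse function whose value at
each critical point equals the index of that point (Smale; see
\cite[Theorem 4.8]{Mil}).
\end{itemize}

\subsection{Fragmentation with a fixed number of factors}

The new ingredient is the following statement.

\begin{thm}\label{thm-frag}
Let $K\subset M$ be compact with $\dim K\le k$, and let $r$ be a
positive integer such that
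\begin{equation}\label{eq-r}
r(n-1-k)>n-1.
\end{equation}
Then every element of $G$ is a product of $r$ elements, each conjugate
in $G$ to an element of $\Diff_0(M\setminus K)$.
\end{thm}

Here is the idea when $K$ is a graph in a three-manifold and $r=3$. The
group $G$ is generated by diffeomorphisms that are supported in a chart
and preserve its vertical lines. A generic planar projection of three
graphs has no triple points, so no vertical line meets all three. A
partition of unity on the plane therefore cuts a generator into three
pieces, each supported away from one of the graphs. These pieces can be
absorbed, one into each factor, by any product of three factors that we
have already built. Thus the number of factors never grows.

\subsection{Earlier work}

The hard part of Theorem \ref{thm-main} is (iii). The proof in
\cite{BIP} follows a graph along an isotopy and removes its crossings
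with a second graph. This takes two kinds of local modification, control
of the supports of all the corrections, and facts about diffeomorphisms
of handlebodies. Tsuboi \cite{T1,T2} developed the removal of crossings
in all odd dimensions and also treated manifolds without handles of
middle index. He reached all even dimensions $n\ge6$ by means of the
Whitney trick \cite{T3}. Fukui, Rybicki and Yagasaki \cite{FRY} refined
the same procedures. The proof of Theorem \ref{thm-frag} replaces this
part of the theory. It involves no crossings, local normal forms or
extension of isotopies.

For odd $n$, the bound of four commutators in \cite{FRY} is better than
ours. For general manifolds of even dimension $n\ge6$, the bounds in
\cite{T3,FRY} depend on a triangulation or a handle decomposition.
General four-manifolds are not covered by those papers. To our
knowledge, the four-dimensional case of Theorem \ref{thm-all} and the
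absolute bound in even dimensions are new. The theorem fails for closed
orientable surfaces of positive genus, by Bowden, Hensel and Webb
\cite{BHW}; for non-orientable surfaces see \cite{Bo} and its references.

The remaining ingredients are known, and we include their proofs.
Section \ref{sec-alg} is a condensed form of the displacement technique
of \cite{BIP,T1}. In particular, the proof of Theorem \ref{thm-main}(i)
is that of \cite{BIP}, and so is the idea used for the circle in Section
\ref{sec-deduce}. Section \ref{sec-morse} adapts the use of flows in
\cite{BIP,T1}. Haller and Teichmann \cite{HT} decomposed diffeomorphisms
near the identity into fibre-preserving ones and cut these by functions
on the base. What we add is that, after a general position argument,
such cutting preserves the length of a factorization.

\medskip
\noindent{\sc Organization of the paper:} Section \ref{sec-alg} proves
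Theorem \ref{thm-main}(i) and bounds norms on diffeomorphisms supported
in certain open sets. Section \ref{sec-morse} finds such a set with a
low-dimensional complement. In Section \ref{sec-deduce} we deduce the
main results from Theorem \ref{thm-frag}, which is proved in Section
\ref{sec-frag}.

\section{Algebraic tools: displacement}\label{sec-alg}

Let $\nu$ be a norm on $G$. The commutator $[a,b]=aba^{-1}b^{-1}$
satisfies $\nu([a,b])\le2\min(\nu(a),\nu(b))$. The next inequality goes
back to Eliashberg and Polterovich \cite{EP}.

\begin{lemma}\label{lem-four}
Let $U\subset M$ be open, and let $F\in G$ satisfy $F(U)\cap U=\emptyset$.
Then $\nu([a,b])\le4\nu(F)$ for all $a,b\in\Diff_0(U)$.
\end{lemma}

\begin{proof}
The element $Fa^{-1}F^{-1}$ is supported in $F(U)$, so it commutes with
$b$. Hence $[a,b]=[[a,F],b]$, which has norm at most
$2\nu([a,F])\le4\nu(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(i)]
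Fix a closed coordinate ball $B$ and non-commuting elements
$a,b\in\Diff_0(\operatorname{Int}B)$. Any $F\ne1$ in $G$ moves some
non-empty open set $U$ off itself. Since $M$ is connected, some element
of $G$ maps $B$ into $U$. Conjugating $a$ and $b$ by this element and
applying Lemma \ref{lem-four}, we obtain $\nu(F)\ge\nu([a,b])/4>0$. This
lower bound is independent of $F$.
\end{proof}

The following notion is a variant of portability from \cite{BIP}.

\begin{defin}\label{def-comp}
An open set $W\subset M$ is {\it compressible} if there are an open set
$U$ and an element $F\in G$ such that
\begin{itemize}
\item[(a)] the sets $F^i(U)$, $i\ge0$, are pairwise disjoint and lie in $W$;
\item[(b)] every compact subset of $W$ is mapped into $U$ by some element of $G$.
\end{itemize}
\end{defin}

\begin{prop}\label{prop-comp}
In this situation, every $h\in\Diff_0(W)$ is a product of two
commutators in $G$ and satisfies $\nu(h)\le6\nu(F)$.
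\end{prop}

\begin{proof}
By (b) we may conjugate $h$ into $\Diff_0(U)$. By (A) we can then write
$h=c_1\cdots c_m$, where $c_i=[a_i,b_i]$ and $a_i,b_i\in\Diff_0(U)$. Put
$h_i=c_{i+1}\cdots c_m$, so that $h_0=h$ and $h_m=1$. For
$x\in\Diff_0(U)$ write $x^{(i)}=F^ixF^{-i}$, and set
$$w=\prod_{i=0}^{m-1}h_i^{(i)},\qquad a=\prod_{i=1}^m a_i^{(i)},\qquad
b=\prod_{i=1}^m b_i^{(i)}.$$
By (a), terms with different superscripts commute. Therefore
$$[w,F]=h\prod_{i=1}^m\big(h_ih_{i-1}^{-1}\big)^{(i)}
=h\prod_{i=1}^m\big(c_i^{-1}\big)^{(i)}=h\,[a,b]^{-1},$$
that is, $h=[w,F][a,b]$. The first commutator has norm at most
$2\nu(F)$. The elements $a,b$ belong to $\Diff_0(W)$, so by (b) they can
be conjugated simultaneously into $\Diff_0(U)$. Lemma \ref{lem-four}
then gives $\nu([a,b])\le4\nu(F)$.
\end{proof}

\section{Topological arguments}

\subsection{Compressible complements}\label{sec-morse}

Recall the usual general position principle: {\it if $M$ is closed and
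$A,B\subset M$ satisfy $\dim A+\dim B<n$, then $\theta(A)\cap
B=\emptyset$ for some $\theta\in G$.} To see this, take vector fields
$X_1,\dots,X_N$ that span every tangent space, and let $\theta_s$ be the
time-one map of $\sum s_jX_j$. On a small ball around $0\in\R^N$, the
maps $s\mapsto\theta_s(x)$, $x\in M$, are all submersions. If $\alpha$
and $\beta$ are among the countably many maps covering $A$ and $B$, the
solutions $(s,p,q)$ of $\theta_s(\alpha(p))=\beta(q)$ thus form a
manifold of dimension less than $N$. So almost every small $s$ will do.

\begin{lemma}\label{lem-morse}
If $M$ is closed, there is a compact set $K\subset M$ with
$\dim K\le\lfloor n/2\rfloor$ whose complement is compressible. For
$M=S^n$ one can take $K$ to be a point.
\end{lemma}

\begin{proof}
Let $u$ be a Morse function as in (B); on the sphere take the height
function, normalized to have range $[0,n]$. Let $\phi_t\in G$ be its
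negative gradient flow. Put $c=\frac n2-\frac14$, which is not a
critical value, and consider the compact invariant sets
$$K=\{x: u(\phi_t x)\ge c\ \text{ for all }t\},\qquad
L=\{x: u(\phi_t x)\le c\ \text{ for all }t\}.$$
Every trajectory converges to critical points in both time directions.
Hence $K$ is the union of the stable manifolds of the critical points of
index greater than $c$, and $L$ is the union of the unstable manifolds
of those of index less than $c$. For a point of index $j$, the stable
and unstable manifolds have dimensions $n-j$ and $j$. Thus
$\dim K\le n/2$ and $\dim L<n/2$. On the sphere, $K$ is the north pole.

We claim:
\begin{itemize}
\item[$(*)$] if $C\subset M\setminus K$ is compact and $V\supset L$ is
open, then $\phi_t(C)\subset V$ for all large $t$.
\end{itemize}
Indeed, the open sets $\{u\circ\phi_t<c\}$ increase with $t$ and cover
$C$, so $u<c$ on $\phi_t(C)$ for all large $t$. In the same way, $u>c$
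on $\phi_{-s}(M\setminus V)$ for some $s$. Hence $\phi_{t+s}(C)$ misses
$M\setminus V$ for all large $t$.

By general position there is $\theta\in G$ such that $\theta(L)$ misses
$K\cup L$. Choose an open $V\supset L$ so small that the closure of
$U=\theta(V)$ also misses $K\cup L$. By $(*)$, the maps $\theta\phi_t$
give condition (b) of Definition \ref{def-comp} for $W=M\setminus K$.
Next apply $(*)$ to the compact set $\overline U$ and the neighbourhood
$M\setminus\overline U$ of $L$. We get $T>0$ such that
$\phi_t(U)\cap U=\emptyset$ for all $t\ge T$. Since $W$ is invariant
under the flow, $F=\phi_T$ satisfies (a).
\end{proof}

\subsection{Spheres, three-manifolds and higher dimensions}\label{sec-deduce}

We first derive the main results from Theorem \ref{thm-frag}.

\begin{proof}[Proof of Theorems \ref{thm-main}(ii), \ref{thm-main}(iii) and \ref{thm-all}]
Take $K$ from Lemma \ref{lem-morse}, and let $F$ be as in Definition
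\ref{def-comp} for $W=M\setminus K$. Inequality \eqref{eq-r} holds for
the following values:
$$
\begin{array}{l|c|c}
 & k & r\\ \hline
M=S^n,\ n\ge2 & 0 & 2\\
n=3\ \text{ or }\ n\ge5 & \lfloor n/2\rfloor & 3\\
n=4 & 2 & 4
\end{array}
$$
By Theorem \ref{thm-frag} and Proposition \ref{prop-comp}, every
$f\in G$ is a product of $2r$ commutators and satisfies
$\nu(f)\le6r\,\nu(F)$ for every norm $\nu$. Together with Theorem
\ref{thm-main}(i), this shows that $G$ is meager.

For the circle we find a factorization with $r=2$ directly. Given
$f\in G$, choose a short closed arc $I$, an interior point $w$ of $I$,
and a point $z\notin I\cup f(I)$. In the line $S^1\setminus\{z\}$, the
increasing embedding $f|_I$ extends to a compactly supported
diffeomorphism $g$. Then $g^{-1}f$ is compactly supported in the line
$S^1\setminus\{w\}$. Compactly supported diffeomorphisms of a line form
a convex set, so $g\in\Diff_0(S^1\setminus\{z\})$ and
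$g^{-1}f\in\Diff_0(S^1\setminus\{w\})$. Rotations conjugate both
subgroups to $\Diff_0(S^1\setminus K)$, and we conclude as before.
\end{proof}

\subsection{Proof of the fragmentation theorem}\label{sec-frag}

\begin{proof}[Proof of Theorem \ref{thm-frag}]
A {\it copy} of $K$ is a set $\psi(K)$ with $\psi\in G$. Let $P$ be the
union of the subgroups $\Diff_0(M\setminus K')$ over all copies $K'$.
This set is invariant under conjugation. We must show that the set $P^r$
of products of $r$ elements of $P$ is all of $G$.

\medskip
\noindent{\sc Step 1: Generators.} Call $g\in G$ {\it vertical} if there
is a chart $E\cong\R^{n-1}\times\R$ in $M$ such that $g$ has compact
support in $E$ and preserves every line $\{x\}\times\R$. Non-trivial
vertical elements exist, and inverses and conjugates of vertical
elements are vertical. Since $G$ is simple, each of its elements is a
product of vertical ones. As $1\in P^r$, it suffices to prove that
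\begin{equation}\label{eq-absorb}
gP^r\subset P^r\quad\text{for every vertical }g.
\end{equation}

\medskip
\noindent{\sc Step 2: Cutting a generator.} {\it Let $g$ be vertical,
let $K_1,\dots,K_r$ be copies of $K$, and let $O_i\supset K_i$ be open
sets. Then there are copies $K_i'\subset O_i$ and elements
$g_i\in\Diff_0(M\setminus K_i')$ such that $g=g_1\cdots g_r$.}

\smallskip
In the chart $E$ write $g(x,y)=(x,y+\gamma(x,y))$ and $\pi(x,y)=x$. The
set $S=\supp\gamma$ is compact, and $1+\partial_y\gamma>0$.

We first arrange that no vertical line meets all $r$ copies inside $S$.
The sets $A_i=\pi(K_i\cap E)$ have dimension at most $k$. The tuples
$(v_1,\dots,v_r)\in(\R^{n-1})^r$ for which $\bigcap_i(A_i+v_i)\ne\emptyset$
form the image of $\R^{n-1}\times A_1\times\dots\times A_r$ under the map
$$(x,z_1,\dots,z_r)\mapsto(x-z_1,\dots,x-z_r).$$
This image has measure zero, because $n-1+rk<r(n-1)$ by \eqref{eq-r}.
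Fix a compactly supported smooth function $\chi$ on $E$ that equals $1$
near $S$, and let $\tau_v\in G$ be the time-one map of the vector field
$\chi\cdot(v,0)$. For small $v$ we have $\tau_v(K_i)\subset O_i$, and
$\tau_v^{-1}(x,y)=(x-v,y)$ on $S$. Choose such small $v_1,\dots,v_r$
with $\bigcap_i(A_i+v_i)=\emptyset$, and put $K_i'=\tau_{v_i}(K_i)$.
Then the compact sets
$$Z_i=\pi(K_i'\cap S)\subset A_i+v_i$$
have no common point.

The complements of the $Z_i$ cover $\R^{n-1}$, so there is a smooth
partition of unity $\rho_1+\dots+\rho_r=1$ on $\R^{n-1}$ with
$\supp\rho_i\cap Z_i=\emptyset$. For a smooth function
$\lambda:\R^{n-1}\to[0,1]$ define
$$g^{\lambda}(x,y)=\big(x,\;y+\lambda(x)\gamma(x,y)\big).$$
Since $1+\lambda\,\partial_y\gamma>0$, this is a diffeomorphism
supported in $S$. Put $\lambda_0=0$, $\lambda_i=\rho_1+\dots+\rho_i$ and
$$g_i=(g^{\lambda_{i-1}})^{-1}g^{\lambda_i}.$$
Then $g_1\cdots g_r=g$. The isotopy
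$(g^{\lambda_{i-1}})^{-1}g^{\lambda_{i-1}+t\rho_i}$, $t\in[0,1]$, joins
the identity to $g_i$. It is supported in the compact set
$S\cap\pi^{-1}(\supp\rho_i)$, which misses $K_i'$. Hence
$g_i\in\Diff_0(M\setminus K_i')$.

\medskip
\noindent{\sc Step 3: Absorbing the pieces.} Let $g$ be vertical and let
$f=f_1\cdots f_r$ with $f_i\in P$. Put $p_0=1$ and $p_i=f_1\cdots f_i$.
The element $p_ip_{i-1}^{-1}=p_{i-1}f_ip_{i-1}^{-1}$ lies in $P$. It is
therefore joined to the identity by an isotopy whose compact support
$C_i$ misses some copy $K_i$ of $K$.

Apply Step 2 with $O_i=M\setminus C_i$. Both $g_i$ and $p_ip_{i-1}^{-1}$
belong to the group $\Diff_0(M\setminus K_i')$. So their product
$g_ip_ip_{i-1}^{-1}$ lies in $P$, and so does its conjugate
$p_{i-1}^{-1}g_ip_i$. Consequently
$$gf=g_1\cdots g_r\,p_r
=(p_0^{-1}g_1p_1)(p_1^{-1}g_2p_2)\cdots(p_{r-1}^{-1}g_rp_r)\in P^r.$$
This proves \eqref{eq-absorb}, and with it the theorem.
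\end{proof}

\begin{rem}
Inequality \eqref{eq-r} has a positive solution $r$ exactly when
$k\le n-2$. On a closed surface other than the sphere, the set $K$ of
Lemma \ref{lem-morse} contains curves. Their projections to a line
contain intervals, and overlaps of intervals survive small translations.
This is where the argument stops in dimension two, as it must by
\cite{BHW}.
\end{rem}

\end{document}
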